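\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{fact}[thm]{Fact}

\newcommand\E{\mathbb{E}}
\newcommand\norm[1]{\| #1 \|}
\newcommand\inner[2]{\langle{#1},{#2}\rangle}
\newcommand\eps{\varepsilon}
\newcommand\Ent{\mathsf{Ent}}
\newcommand\Sw{\mathsf{Sw}}
\newcommand\supp{\mathsf{supp}}
\newcommand\ii{\mathbf{i}}

\title{Quasi-polynomial Bounds for Moser's Cube Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A geometric line in $\{-1,0,1\}^n$ is a triple of distinct collinear points. How large can a subset of the cube be if it contains no such line? Moser asked this in 1970. We prove that the density of such a set is $O(\exp(-c(\log n)^{1/3}))$ for an absolute constant $c>0$. The best earlier bound that we know of is $O((\log\log\log\log n)^{-c})$, which comes from the density Hales--Jewett theorem. There are line-free sets of density $\Omega(1/\sqrt n)$, so our result determines, up to a quasi-polynomial, the dimension in which a given density forces a line.
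\end{abstract}

\section{Introduction}
Moser's cube problem~\cite{Moser} asks for the size of the largest $A\subseteq\{-1,0,1\}^n$ that contains no \emph{geometric line}, that is, no triple $y-d,y,y+d$ with $d\neq0$. We call such a set \emph{line-free}. The points with exactly $\lfloor n/3\rfloor$ zeros lie on a sphere, so they form a line-free set of density $\Omega(1/\sqrt n)$~\cite{Komlos,Chvatal}. Later constructions have improved only the constant~\cite{PolyMoser}.

Upper bounds have come from the density Hales--Jewett theorem, since every combinatorial line is a geometric line. The work of Furstenberg and Katznelson~\cite{FK} shows that line-free sets have density $o(1)$, and the Polymath proof~\cite{PolyDHJ} gives $O(1/\sqrt{\log^* n})$. Bhangale, Khot, Liu and Minzer~\cite{BKLMlines} improved this to $O((\log\log\log\log n)^{-c})$; see~\cite{Minzer} for a recent survey.

A geometric line is also a $3$-term progression whose common difference is restricted. For restricted progressions in $\mathbb{F}_p^n$, Bhangale, Khot and Minzer~\cite{BKM} introduced the following strategy. An inverse theorem shows that a progression-free set correlates with a product function. One then \emph{identifies} coordinates in disjoint groups, chosen so that the product function becomes constant. Identification respects the restriction on the difference, and so the resulting density increment can be iterated. In this paper we apply their strategy to Moser's problem.

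\subsection{Main Result}
\begin{thm}\label{thm:main}
There are absolute constants $c,C>0$ such that every line-free $A\subseteq\{-1,0,1\}^n$ satisfies
\[
|A|\leq C\cdot3^n\exp\left(-c(\log n)^{1/3}\right).
\]
\end{thm}

\begin{remark}
We comment on the scope of the theorem.
\begin{enumerate}
\item The least dimension beyond which every set of density $\delta$ contains a line lies between $\Omega(\delta^{-2})$ and $\exp(O(\log^3(1/\delta)))$. We do not determine its exact order, nor whether it is polynomial.
\item Every $r$-coloring of the cube has a monochromatic geometric line once $n\geq\exp(C'\log^3r)$, for an absolute constant $C'$. The bound that follows from Conlon's result on combinatorial lines~\cite{Conlon} is doubly exponential in a power of $r$.
\item The proof uses the freedom to choose the sign of each coordinate of $d$. It gives no bound for combinatorial lines.
\end{enumerate}
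\end{remark}

\subsection{Our Techniques}
This section is an informal overview, and the proofs do not depend on it.

\subsubsection{Midpoints and Characters}
Let $f=1_A$, take two random points $x,z$ with the same zero set, and let $y$ be their midpoint. If $A$ is line-free, then the \emph{dual function} $\E[f(x)f(z)\mid y]$ is negligible on $A$. Dual functions are controlled by the swap norm of Bhangale, Khot, Liu and Minzer~\cite{BKLMswap}, and the relevant product functions are the characters $e^{\ii\theta\cdot y}$.

We need an inverse theorem for this norm with polynomial losses. We prove one in a weak form: given many disjoint sets of coordinates, it finds a character on one of them. The proof starts from the product test of Harrow and Montanaro~\cite{HM}, and is in the spirit of correlation rounding~\cite{BH}.

\subsubsection{From Characters to a Density Increment}
Three obstacles separate this from Theorem~\ref{thm:main}.
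\begin{enumerate}
\item The midpoint of a line has more zeros than its endpoints. As in~\cite{PolyDHJ}, we therefore use a measure under which the number of zeros is uniform. The usual way of restoring this measure after each step replaces the dimension by its square root.
\item One character gives only a small increment, so using them one at a time takes polynomially many steps in the inverse density.
\item The set $A$ may have unrelated structure on different zero sets, and such structure need not give a denser subspace.
\end{enumerate}

\paragraph{The first obstacle.}
We make the identifications of~\cite{BKM} at random. Given a homomorphism $L$ from $\mathbb{Z}^m$ to a finite group $G$, the pigeonhole principle finds a signed relation among any $b>\log_2|G|$ coordinates. We extract relations from random $b$-sets until almost every coordinate is used. A random one of these relations is very hard to detect, so nearly linearly many can be planted without changing the measure much (Lemma~\ref{lem:identify}).

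\paragraph{The second obstacle.}
The cost of this identification is polynomial in $\log|G|$. We can therefore fix polynomially many characters at once, as Heath-Brown~\cite{HB} and Szemer\'edi~\cite{Sz} did for Roth's theorem. This is enough to make a whole dual function nearly constant (Lemma~\ref{lem:approx}).

\paragraph{The third obstacle.}
We track a second quantity, the entropy of the density of $A$ as a function of the zero set; compare Fox's proof of the removal lemma~\cite{Fox}. The characters are read off from the midpoint, so they are shared by many zero sets of the endpoints. We deduce that either the density doubles on a subspace or the entropy increases (Lemma~\ref{lem:step}). Starting from density $\delta$, this can happen only $O(\log^2(1/\delta))$ times.

\section{Preliminaries}
Throughout, $\Sigma=\{-1,0,1\}$ and $Z(y)=\{i: y_i=0\}$. Logarithms are natural, implied constants are absolute, and unmarked norms are $L_2$ norms. Two distributions are \emph{$\eps$-close} if their total variation distance is at most $\eps$.

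\subsection{Measures and Subspaces}
Let $\mu_q$ be the distribution on $\Sigma$ with $\mu_q(0)=q$ and $\mu_q(1)=\mu_q(-1)$. For an interval $I$, let $\kappa_I$ be the distribution on $\Sigma^m$ obtained by choosing $q\in I$ uniformly and then sampling from $\mu_q^{\otimes m}$. Put $\nu=\kappa_{[0,1]}$. Under $\nu$ the number of zeros is uniform in $\{0,\ldots,m\}$, and the marginal of $\nu$ on any set of coordinates is again $\nu$.

Call a distribution \emph{symmetric} if it is invariant under permutations and sign changes of the coordinates. The distance between two symmetric distributions equals the distance between their laws of $|Z(y)|$.

\begin{definition}
A subspace of $\Sigma^n$ of dimension $m$ is a set $V=\{w+\sum_{j=1}^m t_jv_j: t\in\Sigma^m\}$, where $w,v_1,\ldots,v_m\in\Sigma^n$ have disjoint supports and each $v_j$ is non-zero. We write $\nu_V$ for the law of this point when $t\sim\nu$, and $A_V\subseteq\Sigma^m$ for the set of $t$ whose point lies in $A$.
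\end{definition}
The parametrization is affine and injective, so $A_V$ is line-free whenever $A$ is. The next claim is a standard change of measure from~\cite{PolyDHJ}.

\begin{claim}\label{claim:start}
If $A\subseteq\Sigma^n$ and $m\leq n/2$, then some subspace $V$ of dimension $m$ has $\nu(A_V)\geq|A|/3^n-O(m/\sqrt n)$.
\end{claim}
\begin{proof}
Fill $m$ random coordinates according to $\nu$ and the others uniformly. The resulting law is symmetric. Under it, and also under the uniform law, the number of zeros is $X\sim\mathrm{Bin}(n-m,1/3)$ plus an independent shift in $[0,m]$. Since $X$ is unimodal, $X$ and $X+1$ are $O(1/\sqrt n)$-close. Hence the two laws are $O(m/\sqrt n)$-close, and the claim follows by averaging.
\end{proof}

Let $\phi_A(Z)$ be the fraction of the points with zero set exactly $Z$ that belong to $A$, and define
\[
\Ent(A)=\E_{y\sim\nu}\left[\phi_A(Z(y))\log\phi_A(Z(y))\right],
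\]
where $0\log0=0$. If $\alpha=\nu(A)$, then $\alpha\log\alpha\leq\Ent(A)\leq0$ by Jensen's inequality. Taylor's theorem gives, for $u\geq0$ and $v>0$,
\begin{equation}\label{eq:taylor}
u\log u\geq u\log v+u-v+\frac{(v-u)_+^2}{2v}.
\end{equation}

\subsection{The Swap Norm}
Let $\mathcal{H}_U$ be the space of complex functions on $\{-1,1\}^U$ with the uniform measure. Suppose $u\in\mathcal{H}_U$, $v\in\mathcal{H}_{U'}$ and $R\subseteq U\cap U'$, and view $u\otimes v$ as a function of two separate inputs. For $S\subseteq R$, the operator $\Sw_S$ exchanges the $S$-coordinates of the two inputs. These operators form a group of commuting self-adjoint involutions, so $\Pi_R=\E_{S\subseteq R}\Sw_S$ is an orthogonal projection. Define
\[
F_R(u,v)=\norm{\Pi_R(u\otimes v)}^2.
\]
The quantity $F_U(u,u)^{1/4}$ is the swap norm of $u$.

\begin{fact}\label{fact:swap}
The following hold.
\begin{enumerate}
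\item $F_R(u,v)\leq F_{R'}(u,v)\leq\norm{u}^2\norm{v}^2$ whenever $R'\subseteq R$.
\item $F_R(u,v)^2\leq F_R(u,u)F_R(v,v)$.
\item Let $u=\sum_i\sqrt{\lambda_i}\,a_i\otimes b_i$ be a singular value decomposition, with $a_i\in\mathcal{H}_{U\setminus R}$ and $b_i\in\mathcal{H}_R$. Then $F_R(u,v)=\sum_i\lambda_iF_R(b_i,v)$ and $F_R(u,u)=\sum_{i,l}\lambda_i\lambda_lF_R(b_i,b_l)$.
\end{enumerate}
\end{fact}
\begin{proof}
The first item holds because $\Pi_R=\Pi_R\Pi_{R'}$, and the third because the $a_i$ are orthonormal and $\Pi_R$ does not act on them. For the second, let $K_u(s,s')=\E_x u(s,x)\overline{u(s',x)}$ for $s,s'\in\{-1,1\}^S$. Then $\inner{\Sw_S(u\otimes v)}{u\otimes v}=\inner{K_u}{K_v}$. Average over $S$ and apply Cauchy--Schwarz.
\end{proof}

A \emph{product function} is a function of the form $\prod_ip_i(x_i)$. The only substantial result that we quote is the following form of~\cite[Theorem 1]{HM}, where $F_U(a,a)$ appears as the acceptance probability of the product test.

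\begin{thm}[Harrow--Montanaro]\label{thm:HM}
If $a\in\mathcal{H}_U$ has $\norm{a}=1$ and $F_U(a,a)\geq1-\eta$, then there is a product function $P$ with $\norm{P}=1$ and $\norm{a-P}^2=O(\eta)$. The implied constant does not depend on $U$.
\end{thm}

\subsection{Dual Functions}\label{sec:dual}
Fix $m\geq3$ and $0<\sigma\leq1/8$, and let $\kappa=\kappa_{[(1+\sigma)/2,(1+2\sigma)/2]}$ on $\Sigma^m$. We work in $(\Sigma^m)^N$ with the measure $\kappa^{\otimes N}$, and call its $N$ factors \emph{blocks}. To sample a random line, take $y\sim\kappa^{\otimes N}$, let $d$ have uniform signs on $Z(y)$ and vanish elsewhere, and put $x=y+d$ and $z=y-d$.

Given the parameters $q$ of all the blocks, the pairs $(x_i,z_i)$ are independent. Each is a pair of uniform signs whose correlation $1-2q$ has absolute value at most $2\sigma$.

\begin{definition}
A dual function is a convex combination of functions $y\mapsto\E[f_1(x)f_2(z)\mid y]$, where $f_1$ and $f_2$ take values in $[-1,1]$.
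\end{definition}
The class of dual functions is closed under negation and contains the constants in $[-1,1]$.

\begin{lemma}\label{lem:cs}
Suppose $f_1,g,f_2$ take values in $[-1,1]$ and $\E[f_1(x)g(y)f_2(z)]\geq\eps>0$, where $\sigma\leq\eps^4/16$. Then $F_U(f_1,f_1)\geq\eps^4/2$, where $U$ is the set of all $mN$ coordinates.
\end{lemma}
\begin{proof}
Fix the parameters $q$ so that the expectation is still at least $\eps$. By the Fourier expansion, if $G,G'$ take values in $[-1,1]$ and $W\subseteq U$, then
\begin{equation}\label{eq:decouple}
\left|\E[G(x_W)G'(z_W)]-\E[G]\,\E[G']\right|\leq2\sigma.
\end{equation}
Given $y$, exchanging $x$ and $z$ on a uniformly random $S\subseteq U$ gives an independent copy of the pair. Write $x=(s,u)$ and $z=(s',u')$ according to $S$ and its complement, and let $K(s,s')=\E_uf_1(s,u)f_1(s',u)$. Cauchy--Schwarz over $y$, followed by~\eqref{eq:decouple} for $(u,u')$, gives
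\[
\eps^2\leq\E\left[f_1(s,u)f_1(s',u)\cdot f_2(s',u')f_2(s,u')\right]\leq\E|K(s,s')|+2\sigma.
\]
Expanding the square and applying~\eqref{eq:decouple} to $(s,s')$ gives $\E[K(s,s')^2]\leq F_U(f_1,f_1)+2\sigma$. Thus $F_U(f_1,f_1)\geq(\eps^2-2\sigma)^2-2\sigma\geq\eps^4/2$.
\end{proof}

\section{Density Increment Tools}
A homomorphism $L\colon\mathbb{Z}^m\to G$ has \emph{complexity at most $b$} if $G$ is an Abelian group of odd order less than $2^b$. Complexities add when homomorphisms are combined into a direct sum. We first cover the level sets of such a map by large subspaces. We then show that a dual function depends on a typical block essentially only through such a map.

\subsection{Random Identifications}
\begin{lemma}\label{lem:identify}
There is an absolute constant $C_1$ for which the following holds. Let $0<\sigma,\eps\leq1/8$, and let $I\subseteq[\sigma,3/4]$ be an interval of length at least $\sigma/2$. Let $m\geq3$ and $b\geq1$ be integers, let $L\colon\mathbb{Z}^m\to G$ have complexity at most $b$, and suppose that
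\[
m\geq\Delta:=\left(\frac{b\log m}{\sigma\eps}\right)^{C_1}.
\]
Then there is a random subspace $V$ of $\Sigma^m$ such that:
\begin{enumerate}
\item $V$ always has dimension at least $m/\Delta$, and $L$ is always constant on $V$.
\item The average of $\nu_V$ is $\eps$-close to $\kappa_I$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\Gamma=\sqrt{2/\sigma}$ and $u_0=\lceil4\Gamma^2b^2\rceil$. For large $C_1$ we have $m\geq u_0$.

\paragraph{Choosing one vector.}
Given $U\subseteq[m]$, we define a random $v\in\Sigma^U$. Start with $U'=U$ and an empty list. While $|U'|\geq u_0$, choose a uniformly random $b$-subset of $U'$. Two of its $2^b$ subsets have indicator vectors with the same image under $L$. Add their difference to the list, and remove its support from $U'$. Once $|U'|<u_0$, add the unit vectors of the remaining coordinates to the list.

The supports of the listed vectors partition $U$. Pad the list with zero vectors to length $m$, and let $v$ be a uniformly random entry times a random sign. Then $|\supp(v)|\leq b$, and
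\begin{equation}\label{eq:v}
\Pr[v_i\neq0]=\frac1m\quad(i\in U),\qquad\Pr[v\neq0]\geq\frac{|U|}{bm},\qquad\Pr[L(v)\neq0]\leq\frac{u_0}m.
\end{equation}
Let $p_S=\Pr[S\subseteq\supp(v)]$. In a round with $|U'|=u$, a given $s$-subset of $U'$ lies in the random $b$-set with probability at most $(b/u)^s$. Each value of $u$ occurs at most once. So for $s\geq2$, Minkowski's inequality gives
\begin{equation}\label{eq:spread}
\Big(\sum_{|S|=s}p_S^2\Big)^{1/2}\leq\frac1m\sum_{u=u_0}^m\binom us^{1/2}\Big(\frac bu\Big)^s\leq\frac1m\sum_{u=u_0}^m\Big(\frac b{\sqrt u}\Big)^s.
\end{equation}

\paragraph{Planting one vector.}
Fix $t\in\Sigma$ and $q\in[\sigma/2,7/8]$. Sample a point from $\mu_q^{\otimes U}$ and overwrite it on $\supp(v)$ by $tv$. We claim that its law is $\eps_0$-close to $\mu_{q'}^{\otimes U}$, where
\[
q'=\Big(1-\frac1m\Big)q+\frac{1_{t=0}}m,\qquad\eps_0=O\Big(\frac{b^2\log m}{\sigma m}\Big).
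\]
For $a\in\Sigma$, the function $\xi_a=1_{\{a\}}/\mu_q(a)-1$ has mean zero and norm at most $\Gamma$ under $\mu_q$. The densities of the two laws with respect to $\mu_q^{\otimes U}$ are
\[
\sum_{S\subseteq U}\E_v\Big[1_{S\subseteq\supp(v)}\prod_{i\in S}\xi_{tv_i}(y_i)\Big]\qquad\text{and}\qquad\sum_{S\subseteq U}\prod_{i\in S}\frac{\xi_t(y_i)+\xi_{-t}(y_i)}{2m}.
\]
The terms with $|S|\leq1$ agree, by~\eqref{eq:v} and the random sign. Within each sum the terms are orthogonal, and their norms are at most $p_S\Gamma^{|S|}$ and $(\Gamma/m)^{|S|}$ respectively. By~\eqref{eq:spread}, the $L_2$ distance between the densities is at most
\[
\sum_{s\geq2}\left(\frac1m\sum_{u=u_0}^m\Big(\frac{\Gamma b}{\sqrt u}\Big)^s+\Big(\frac\Gamma{\sqrt m}\Big)^s\right)=O\Big(\frac{\Gamma^2b^2\log m}m\Big),
\]
since all the ratios are at most $1/2$. This proves the claim.

\paragraph{Planting many vectors.}
Let $M=\lfloor m/\sqrt\Delta\rfloor$ and $U_1=[m]$. For $j=1,\ldots,M$, choose $v_j$ from $U_j$ as above and put $U_{j+1}=U_j\setminus\supp(v_j)$. Choose $q\in I$ uniformly, and let $w$ be sampled from $\mu_q^{\otimes U_{M+1}}$ and vanish elsewhere. Consider $y=w+\sum_jt_jv_j$.

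Fix $q$ and $t\in\Sigma^M$. Define $q_{M+1}=q$ and $q_j=(1-1/m)q_{j+1}+1_{t_j=0}/m$. All these numbers are within $M/m\leq\sigma/2$ of $q$. By the claim and downward induction on $j$, the law of $y_{U_j}$ given $v_1,\ldots,v_{j-1}$ is $(M+1-j)\eps_0$-close to $\mu_{q_j}^{\otimes U_j}$. In particular, the law of $y$ is $M\eps_0$-close to $\mu_{q_1}^{\otimes m}$.

When $q$ is uniform in $I$, the number $q_1$ is uniform in an interval whose endpoints are within $M/m$ of those of $I$. Hence, for every $t$, the law of $y$ is within $M\eps_0+O(M/(\sigma m))\leq\eps/2$ of $\kappa_I$. The same then holds for $t\sim\nu$.

Let $V$ be the subspace given by $w$ and the non-zero $v_j$. For $t\sim\nu$, the law of $y$ given these vectors is $\nu_V$. Since $|U_j|\geq m/2$, by~\eqref{eq:v} the dimension of $V$ stochastically dominates $\mathrm{Bin}(M,1/(2b))$. It is therefore at least $M/(4b)\geq m/\Delta$, except with probability $8b/M$. Also, $L(v_j)=0$ for all $j$ except with probability $Mu_0/m$. For large $C_1$ these two probabilities sum to at most $\eps/2$, and conditioning on both good events completes the proof.
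\end{proof}

\subsection{Finding a Character on One of Many Sets}
For $f\in\mathcal{H}_U$, $B\subseteq U$ and $a\in\mathcal{H}_B$, write $f_a=\E_{x_B}[f\overline a]\in\mathcal{H}_{U\setminus B}$. Note that $\norm{f_a}\leq\norm f\norm a$.

\begin{lemma}\label{lem:swapinv}
There is an absolute constant $C_2$ for which the following holds. Let $0<\eps\leq1/2$, and let $f\colon\{-1,1\}^U\to[-1,1]$ satisfy $F_U(f,f)\geq\eps$. Then every family of at least $\eps^{-C_2}$ disjoint subsets of $U$ has a member $B$ such that $\norm{f_\chi}^2\geq\eps/16$ for some $\chi(x_B)=e^{\ii\theta\cdot x_B}$ with $\theta\in\mathbb{R}^B$.
\end{lemma}
\begin{proof}
Let $r=\lceil16\log(4/\eps)/\eps\rceil$, and let $K$ be a large fixed power of $\lceil1/\eps\rceil$. Form disjoint sets $W_1,\ldots,W_K$, each a union of $r$ members of the family. Put $R_j=W_j\cup\dots\cup W_K$, $R_{K+1}=\emptyset$ and $\gamma=\eps/2$, and define
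\[
\Phi_j=\max\left\{F_{R_j}(u,f)+\gamma F_{R_j}(u,u):u\in\mathcal{H}_{R_j},\ \norm u=1\right\}.
\]
The first and third items of Fact~\ref{fact:swap}, applied to $f$, show that $\eps\leq\Phi_j\leq2$. So some $j\leq K$ has $\Phi_{j+1}\leq\Phi_j+\gamma\eta$, where $\eta=2/(\gamma K)$. Let $u$ attain $\Phi_j$, and write $W=W_j$ and $R=R_{j+1}$. Put
\[
X=F_{W\cup R}(u,f),\quad Y=F_{W\cup R}(u,u),\quad X'=F_R(u,f),\quad Y'=F_R(u,u).
\]
Then $X'\geq X\geq\eps-\gamma=\eps/2$ and $Y'\geq Y\geq X^2\geq\eps^2/4$. By the choice of $j$, every random unit vector $b\in\mathcal{H}_R$ with $\E F_R(b,f)=X'$ satisfies
\begin{equation}\label{eq:stall}
X'+\gamma\,\E F_R(b,b)\leq X+\gamma(Y+\eta).
\end{equation}

\paragraph{The maximizer nearly factors.}
Write $u=\sum_i\sqrt{\lambda_i}\,a_i\otimes b_i$ as in Fact~\ref{fact:swap}, with $\lambda_1$ the largest weight, and let $F_{il}=F_R(b_i,b_l)$. First take $b=b_i$ with probability $\lambda_i$. Since $F_{il}\leq(F_{ii}+F_{ll})/2$, inequality~\eqref{eq:stall} gives
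\begin{equation}\label{eq:first}
Y\leq Y'\leq\sum_i\lambda_iF_{ii}\leq Y+\eta,\qquad X'\leq X+\eta.
\end{equation}
Next take $b=\sum_i\sqrt{\lambda_i}\,\zeta_ib_i$, where the $\zeta_i$ are independent and uniform on the unit circle. Again $\E F_R(b,f)=X'$. We have $\Pi_R(b_i\otimes b_l)=\Pi_R(b_l\otimes b_i)$, and the monomials $\zeta_i\zeta_l$ with $i\leq l$ are orthonormal. Therefore
\[
\E F_R(b,b)=\sum_i\lambda_i^2F_{ii}+4\sum_{i<l}\lambda_i\lambda_lF_{il}=2Y'-\sum_i\lambda_i^2F_{ii}.
\]
By~\eqref{eq:stall} this is at most $Y+\eta$. Together with~\eqref{eq:first}, we get
\[
Y-\eta\leq\sum_i\lambda_i^2F_{ii}\leq\lambda_1(Y+\eta).
\]
Thus $\lambda_1\geq1-8\eta/\eps^2$, and $\norm{u-a_1\otimes b_1}\leq\xi:=4\sqrt\eta/\eps$. Replacing $u$ by $a_1\otimes b_1$ changes each of $X,Y,X',Y'$ by $O(\xi)$.

\paragraph{Its first factor gives a product function.}
It follows that $F_W(a_1,a_1)F_{11}\geq Y-O(\xi)$ and $F_{11}\leq Y+O(\xi)$. So $F_W(a_1,a_1)\geq1-O(\xi/\eps^2)$, and Theorem~\ref{thm:HM} gives a product function $P$ of norm $1$ with $\norm{a_1-P}^2=O(\xi/\eps^2)$.

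Let $\omega=\Pi_R(b_1\otimes f)$. As projections, $\Pi_W\preceq(\mathrm{Id}+\Sw_W)/2$. Also,
\[
\inner{\Sw_W(a_1\otimes\omega)}{a_1\otimes\omega}=\norm{\Pi_R(b_1\otimes f_{a_1})}^2\leq\norm{f_{a_1}}^2.
\]
Hence $2F_{W\cup R}(a_1\otimes b_1,f)\leq F_R(b_1,f)+\norm{f_{a_1}}^2$. By~\eqref{eq:first},
\[
\norm{f_{a_1}}^2\geq2X-X'-O(\xi)\geq\eps/2-O(\xi).
\]
For $K$ large enough we conclude that $\norm{f_P}^2\geq\eps/4$.

\paragraph{Passing to a character.}
Write $P=P_1\otimes\dots\otimes P_r$ according to the members of the family inside $W$, with $\norm{P_l}=1$. Since $|f|\leq1$, we have $\prod_l\norm{P_l}_1\geq\norm{f_P}\geq\sqrt\eps/2$. So some $l$ has $\norm{P_l}_1\geq(\eps/4)^{1/(2r)}$. Let $\chi$ be obtained from $P_l$ by replacing each value of each factor by its phase, where zero has phase $1$. Then
\[
\norm{P_l-\chi}^2=2-2\norm{P_l}_1\leq\log(4/\eps)/r\leq\eps/16.
\]
As $\norm{f_{P_l}}\geq\norm{f_P}$, we get $\norm{f_\chi}\geq\sqrt\eps/4$. Finally, every function of modulus one on $\{-1,1\}$ is a constant of modulus one times $e^{\ii\theta x}$ for some real $\theta$.
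\end{proof}

We now transfer this to the midpoint, in the setting of Section~\ref{sec:dual}. The first step, which replaces a function by a conditional expectation of the other two, is a standard device; see for example~\cite{PP}.

\begin{lemma}\label{lem:midinv}
There is an absolute constant $C_3$ for which the following holds. Let $0<\eps\leq1/2$ and $\sigma\leq\eps^{C_3}$. Let $g\colon(\Sigma^m)^N\to[-1,1]$ satisfy $\inner gD\geq\eps$ for some dual function $D$. Then every family of at least $\eps^{-C_3}$ disjoint sets of blocks has a member $B$ such that, for some real vector $\theta$,
\[
\norm{\E_{y_B}[g(y)e^{-\ii\theta\cdot y_B}]}\geq\eps^{C_3}.
\]
\end{lemma}
\begin{proof}
There are $f_1,f_2$ with values in $[-1,1]$ such that $\E[f_1(x)g(y)f_2(z)]\geq\eps$. Put $f(x)=\E[g(y)f_2(z)\mid x]$. Then $\E[f(x)g(y)f_2(z)]=\norm f^2\geq\eps^2$, so $F_U(f,f)\geq\eps^8/2$ by Lemma~\ref{lem:cs}.

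Let $\beta=\eps^8/32$ and $r=\lceil4/\beta^2\rceil$. Apply Lemma~\ref{lem:swapinv} to disjoint unions of $r$ members of the family. We get such a union $W$ and a character $\chi=e^{\ii\theta\cdot x_W}$ with $\norm{f_\chi}^2\geq\beta$. Since $x=2y-z$,
\[
\beta\leq\E\left[e^{-\ii\theta\cdot x_W}\overline{f_\chi(x_{U\setminus W})}\,g(y)f_2(z)\right]=\E\left[g(y)e^{-2\ii\theta\cdot y_W}H(y)\right],
\]
where $H(y)=\E[e^{\ii\theta\cdot z_W}\overline{f_\chi(x_{U\setminus W})}f_2(z)\mid y]$.

Given $y$, the pairs $(x_i,z_i)$ are independent and $\E[z_i\mid y]=y_i$. So for each fixed $y_{U\setminus W}$ we have $H=\sum_{S\subseteq W}c_S\prod_{i\in S}y_i$, where the $c_S$ are the Fourier coefficients of a function bounded by $1$. These monomials are orthogonal, and their squared norms are at most $2^{-|S|}$. Let $H_B$ be obtained from $H$ by setting $y_B=0$. Summing over the $r$ members $B$ inside $W$,
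\[
\sum_B\norm{H-H_B}^2\leq\max_{s\geq0}s2^{-s}\leq1.
\]
Thus $\norm{H-H_B}\leq\beta/2$ for some $B$. As $H_B$ does not depend on $y_B$ and the blocks are independent, $\norm{\E_{y_B}[g(y)e^{-2\ii\theta_B\cdot y_B}]}\geq\beta/2$.
\end{proof}

\subsection{Approximating Dual Functions}
Given a homomorphism $L_k$ on the $k$th block, let $P_k$ be the conditional expectation given $L_k(y_k)$ and all the other blocks.

\begin{lemma}\label{lem:approx}
There is an absolute constant $C_4$ for which the following holds. If $0<\eps\leq1/2$, $\sigma\leq\eps^{C_4}$ and $D$ is a dual function on $(\Sigma^m)^N$, then there are $L_1,\ldots,L_N$ of complexity at most $\eps^{-C_4}\log m$ such that
\[
\sum_{k=1}^N\norm{D-P_kD}^2\leq\eps N+\eps^{-C_4}.
\]
\end{lemma}
\begin{proof}
Let $\beta=(\eps/2)^{C_3}$, $K=\lceil1/\beta\rceil$, $r=\lceil4\sqrt K/\beta\rceil$ and $N_0=Kr$. Let $Q$ be the least odd integer exceeding $2\pi rm/\beta$. Divide the blocks into sets of size $N_0$. The leftover blocks contribute at most $N_0$ to the sum. It is therefore enough to treat one such set $J$, and to achieve $\E_{k\in J}\norm{D-P_kD}^2\leq\eps$.

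Start with trivial homomorphisms, and suppose that this inequality fails. Put
\[
g=\tfrac12\left(D-\E_{k\in J}P_kD\right).
\]
Then $|g|\leq1$ and $\inner gD>\eps/2$. The $P_k$ are commuting projections, so we have an orthogonal decomposition $D=\sum_{S\subseteq J}D_S$ in which $P_kD_S$ equals $0$ for $k\in S$ and $D_S$ for $k\in J\setminus S$. In these terms $g=\frac12\sum_S(|S|/N_0)D_S$.

For $B\subseteq J$ let $P_B=\prod_{k\in B}P_k$. This operator keeps exactly the terms with $S\cap B=\emptyset$. So a random $r$-subset $B$ has
\[
\E\norm{P_Bg}^2\leq\max_{0\leq s\leq1}s^2(1-s)^r\leq r^{-2}.
\]
Hence $J$ can be partitioned into $K$ sets $B$ of size $r$, each with $\norm{P_Bg}\leq\sqrt K/r\leq\beta/4$.

Lemma~\ref{lem:midinv} gives a part $B$ and a character on it whose correlation with $g$ is at least $\beta$. Round its frequencies to multiples of $2\pi/Q$. The correlation remains at least $\beta/2$, and the character is now determined by one homomorphism to $\mathbb{Z}/Q\mathbb{Z}$ on each block of $B$. Append these to the $L_k$, and denote the new projections by $P'_k$. Then $\norm{P'_Bg}\geq\beta/2$.

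All the old and new projections commute, and $P'_B-P_B\preceq\sum_{k\in B}(P'_k-P_k)$. Moreover $g$ is the image of $D$ under a contraction that commutes with them. It follows that
\[
\sum_{k\in B}\left(\norm{P'_kD}^2-\norm{P_kD}^2\right)\geq\norm{(P'_B-P_B)D}^2\geq\norm{(P'_B-P_B)g}^2\geq\beta^2/16.
\]
Since $\sum_{k\in J}\norm{P_kD}^2\leq N_0$, the process stops after at most $16N_0/\beta^2$ rounds. Each round adds at most $\log_2Q$ to each complexity.
\end{proof}

In the application, the function to be averaged over block $k$ depends on $k$, and it is a dual function only of the later blocks. From now on we allow $L_k$ to depend on $y_1,\ldots,y_{k-1}$. Each $P_k$ is still an orthogonal projection.

\begin{lemma}\label{lem:adaptive}
There is an absolute constant $C_5\geq3$ for which the following holds. Let $0<\eps\leq1/2$ and $\sigma\leq\eps^{C_5}$. Let $\psi_1,\ldots,\psi_N$ be functions on $(\Sigma^m)^N$ such that $\psi_k$ is a dual function of $y_{k+1},\ldots,y_N$ for every fixing of $y_1,\ldots,y_k$. Then there are $L_k$, depending on $y_1,\ldots,y_{k-1}$ and of complexity at most $N\eps^{-C_5}\log m$, such that
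\[
\Big\|\sum_{k=1}^N(\psi_k-P_k\psi_k)\Big\|\leq\eps N+\eps^{-C_5}.
\]
\end{lemma}
\begin{proof}
Let $\eta=(\eps^2/7)^2$. If $N\leq\eta^{-C_4-1}$, then trivial homomorphisms suffice, so assume otherwise. We define the $L_k$ in order, starting with $L_1$ trivial.

Once $L_k$ is defined, put $u_k=\psi_k-P_k\psi_k$. The operator $P_k$ averages over $y_k$ with weights that do not depend on the later blocks. So for every fixing of $y_1,\ldots,y_k$, the function $u_k/2$ is dual. Apply Lemma~\ref{lem:approx} to it with parameter $\eta$, obtaining a homomorphism on each block $l>k$. Let $L_l$ be the direct sum of the homomorphisms obtained for block $l$ from all $k<l$.

Refining a homomorphism only improves the approximation, so
\[
\sum_{l>k}\norm{u_k-P_lu_k}^2\leq4(\eta N+\eta^{-C_4})\leq8\eta N.
\]
Since $P_lu_l=0$ and $\norm{u_l}\leq1$, we have $|\inner{u_k}{u_l}|\leq\norm{u_k-P_lu_k}$. By Cauchy--Schwarz,
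\[
\Big\|\sum_ku_k\Big\|^2\leq N+2N^2\sqrt{8\eta}\leq7\sqrt\eta\,N^2=\eps^2N^2.\qedhere
\]
\end{proof}

\section{Proof of the Main Result}

\subsection{The Basic Increment}
\begin{lemma}\label{lem:step}
There are absolute constants $C_6,\delta_0>0$ for which the following holds with $c_0=10^{-4}$. Let $0<\delta\leq\delta_0$ and $n\geq3$, and suppose that $n':=n(\delta/\log n)^{C_6}\geq1$. If $A\subseteq\Sigma^n$ is line-free and $\alpha=\nu(A)\geq\delta$, then one of the following occurs.
\begin{enumerate}
\item Density increment: some subspace $V$ of dimension at least $n'$ has $\nu(A_V)\geq2\alpha$.
\item Entropy increment: there is a random subspace $V$, always of dimension at least $n'$, with
\[
|\E\,\nu(A_V)-\alpha|\leq\delta^3\qquad\text{and}\qquad\E\,\Ent(A_V)\geq\Ent(A)+c_0\alpha.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Write $f=1_A$ and $\phi=\phi_A$, and assume that the first item fails. Set
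\[
a=\frac{\delta^2}{16},\qquad\eps=\delta^5,\qquad\sigma=\eps^{C_5},\qquad K=\lceil\eps^{-C_5-1}\rceil,\qquad m=\lfloor\eps n/K\rfloor,
\]
and $b=\lceil K\eps^{-C_5}\log m\rceil$. Let $\Delta$ be as in Lemma~\ref{lem:identify}. It is at most a fixed power of $(\log n)/\delta$. So for large $C_6$ we have $m\geq3$, $m/\Delta\geq n'$ and $(3/4)^m\leq a^2$.

\paragraph{A chain of zero sets.}
Choose $K$ disjoint ordered $m$-tuples of coordinates uniformly at random, and call them blocks. On the other coordinates choose $w\sim\nu$. Independently for each block $l$, do the following.
\begin{itemize}
\item Choose $\tau_l\in[\sigma,2\sigma]$ uniformly, and put each coordinate of the block in $T_l$ independently with probability $\tau_l$.
\item Let $y_l$ vanish on $T_l$ and have independent $\mu_{1/2}$ entries elsewhere. Thus $y_l\sim\kappa$.
\item Choose a uniform sign vector $s_l$, and let $s'_l$ be $s_l$ with its entries in $T_l$ replaced by zeros.
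\end{itemize}
For $j\in[K]$ put
\[
p_j=(y_1,\ldots,y_{j-1},s'_j,s_{j+1},\ldots,s_K,w),\qquad Z_j=Z(p_j).
\]
Then $Z_1\subseteq\dots\subseteq Z_K$. The law of $p_j$ is symmetric, and $|Z_j|$ is a uniform element of $\{0,\ldots,n-Km\}$ plus an independent shift in $[0,Km]$. So this law is $\eps$-close to $\nu$. By Cauchy--Schwarz,
\begin{equation}\label{eq:sperner}
\sum_{k<j}\E[\phi(Z_k)\phi(Z_j)]\geq\frac{K^2(\alpha-\eps)^2-K}2\geq\frac{K^2\alpha^2}4.
\end{equation}

For $k<j$, let $d$ have uniform signs on $Z_j\setminus Z_k$ and vanish elsewhere. Put $x=p_j+d$ and $z=p_j-d$. Both have zero set $Z_k$ and the same law as $p_k$. Define
\[
\Theta_{k,j}=\phi(Z_k)-\frac{f(x)f(z)}{\phi(Z_k)}
\]
if $\phi(Z_k)\geq a$, and $\Theta_{k,j}=0$ otherwise.

Given $Z_k$ and $Z_j$, the signs of $p_j$ are uniform, so $\E[f(p_j)\phi(Z_k)]=\E[\phi(Z_j)\phi(Z_k)]$. Since $A$ is line-free, $f(x)f(p_j)f(z)=0$ unless $d=0$. Looking only at block $k$, we see that $\Pr[d=0]\leq(3/4)^m\leq a^2$. Therefore $\E[f(p_j)\Theta_{k,j}]\geq\E[\phi(Z_j)\phi(Z_k)]-2a$, and~\eqref{eq:sperner} gives
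\begin{equation}\label{eq:linefree}
\sum_{k<j}\E[f(p_j)\Theta_{k,j}]\geq\frac3{16}K^2\alpha^2.
\end{equation}

\paragraph{Averaging the midpoint.}
Fix $j$. Let $e$ consist of the positions of the blocks and all the entries of $p_j$ outside the first $j-1$ blocks. Given $e$, the tuple $(y_1,\ldots,y_{j-1})$ has law $\kappa^{\otimes(j-1)}$. Consider the following functions of this tuple:
\[
g=f(p_j),\qquad\psi_k=\frac a2\,\E[\Theta_{k,j}\mid e,y_1,\ldots,y_{j-1}]\quad(k<j).
\]
We check that Lemma~\ref{lem:adaptive} applies. Fix $y_1,\ldots,y_k$, and also fix $T_k$ and the entries of $d$ in blocks $k$ and $j$. This determines $Z_k$. On the blocks strictly between $k$ and $j$, the triple $(x,p_j,z)$ is then exactly the random line of Section~\ref{sec:dual}. If $\phi(Z_k)\geq a$, then $\frac a2\Theta_{k,j}$ is the average of the constant $a\phi(Z_k)$ and the product $-\frac a{\phi(Z_k)}f(x)\cdot f(z)$, and otherwise it is zero. Averaging over the extra data shows that $\psi_k$ is a dual function of $y_{k+1},\ldots,y_{j-1}$.

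We obtain homomorphisms $L_k$ of complexity at most $b$, depending on $j,e,y_1,\ldots,y_{k-1}$. Let $g_{k,j}=P_kg$. Since $P_k$ is self-adjoint,
\[
\Big|\sum_{k=1}^{j-1}\E[(g-g_{k,j})\Theta_{k,j}\mid e]\Big|=\frac2a\Big|\Big\langle g,\sum_{k=1}^{j-1}(\psi_k-P_k\psi_k)\Big\rangle\Big|\leq\frac{4\eps K}a\leq\frac{K\delta^2}{16}.
\]
Sum over $j$ and compare with~\eqref{eq:linefree}. There are fewer than $K^2/2$ pairs, so some $k<j$ satisfy
\begin{equation}\label{eq:pair}
\E[g_{k,j}\Theta_{k,j}]\geq\alpha^2/4.
\end{equation}
Fix this pair, and write $\Theta=\Theta_{k,j}$ and $L=L_k$. Let $O$ consist of the positions of the blocks and the entries of $p_j$ and $d$ outside block $k$. Then $O$ determines $L$, and it is independent of the entries $(x_k,y_k,z_k)$ of the line in block $k$.

\paragraph{Using the absence of a density increment.}
Fix $O$, and let $E\subseteq\Sigma^m$ be the set of $y_k$ for which $g_{k,j}>3\alpha$. It is a union of level sets of $L$. Apply Lemma~\ref{lem:identify} to $L$ and $\kappa$, and regard the resulting $V$ as a subspace of $\Sigma^n$ by fixing the other coordinates as in $p_j$. Each $V$ is contained in $E$ or disjoint from it, and has $\nu(A_V)<2\alpha$. So
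\[
3\alpha\kappa(E)\leq\E_{y_k\sim\kappa}[g1_E]\leq2\alpha\Pr[V\subseteq E]+\eps\leq2\alpha\kappa(E)+3\eps.
\]
Thus $\kappa(E)\leq3\eps/\alpha$ for every $O$. Put $G=\min(g_{k,j}/(3\alpha),1)$. Since $\Theta\leq1$ and $g_{k,j}\leq1$, inequality~\eqref{eq:pair} yields
\begin{equation}\label{eq:G}
\E[G\Theta]\geq\frac\alpha{12}-\frac\eps{\alpha^2}\geq\frac\alpha{16}.
\end{equation}

\paragraph{Averaging the endpoints.}
Define
\[
h=\E[f(x)\mid O,T_k,L(x_k)],\qquad h'=\E[f(z)\mid O,T_k,L(z_k)].
\]
Given $O$ and $T_k$, the vectors $x_k$ and $z_k$ are independent, with uniform signs off $T_k$. They remain independent after conditioning on $L(x_k)$ and $L(z_k)$. These two values determine $L(y_k)$, because $2y_k=x_k+z_k$ and the group has odd order. Together with $O$, they therefore determine $G$. So we may replace $f(x)f(z)$ by $hh'$ in~\eqref{eq:G}.

Abbreviate $\phi=\phi(Z_k)$. We have $1-uv\leq(1-u)_++(1-v)_+$ for $u,v\geq0$. Using this and the symmetry between $x$ and $z$,
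\[
\frac\alpha{16}\leq\E(\phi-h)_++\E(\phi-h')_+=2\,\E(\phi-h)_+.
\]
The law of $x$ is symmetric, so $\E[h\mid Z_k]=\E[f(x)\mid Z_k]=\phi$. In particular $h=0$ when $\phi=0$. Also $\E\phi\leq2\alpha$ and $\E[\phi\log\phi]\geq\Ent(A)-\eps$. By~\eqref{eq:taylor} and Cauchy--Schwarz,
\begin{equation}\label{eq:gain}
\E[h\log h]\geq\E[\phi\log\phi]+\frac{(\E(\phi-h)_+)^2}{2\,\E\phi}\geq\Ent(A)-\eps+\frac\alpha{4096}.
\end{equation}

\paragraph{Passing to subspaces.}
Given $O$, the vector $x_k$ has law $\kappa_{[\sigma,2\sigma]}$, and $h$ is a function of its zero set $T_k$ and of $L(x_k)$. Sample $O$, and then sample $V$ from Lemma~\ref{lem:identify} applied to $L$ and the interval $[\sigma,2\sigma]$. Regard $V$ as a subspace of $\Sigma^n$ by fixing the other coordinates as in $x$. The average of $\nu_V$ is $\eps$-close to the law of $x$, so $|\E\,\nu(A_V)-\alpha|\leq2\eps\leq\delta^3$.

Since $L$ is constant on $V$, the value of $h$ at a point of $V$ depends only on the zero set of that point. Apply~\eqref{eq:taylor}, without its last term, with $u=\phi_{A_V}$ and $v=h+\eps$. This gives
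\[
\Ent(A_V)\geq\E_{\nu_V}\left[f\log(h+\eps)+f-h-\eps\right].
\]
The integrand is $O(\log(1/\eps))$ in absolute value, and for each $O$ the average of $\nu_V$ is $\eps$-close to the conditional law of $x$. Averaging, and using the definition of $h$, we get
\[
\E\,\Ent(A_V)\geq\E[h\log h]-O(\eps\log(1/\eps)).
\]
For small $\delta_0$, this and~\eqref{eq:gain} give the second item.
\end{proof}

\subsection{Iterating the Increment}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $n$ is large and that $\delta_0$ is sufficiently small. Let $\delta=\min(|A|/(4\cdot3^n),\delta_0)$. If $\delta\leq n^{-1/4}$ there is nothing to prove. Otherwise, Claim~\ref{claim:start} gives a line-free $A_0\subseteq\Sigma^{n_0}$ with $n_0=\lfloor n^{1/5}\rfloor$ and $\nu(A_0)\geq2\delta$.

Put $\ell=\log(1/\delta)$ and $\lambda=4\ell$. For a non-empty set $B$ with $\nu(B)=\alpha$, define
\[
\Psi(B)=\frac{\Ent(B)}\alpha+\lambda\log\alpha,\qquad\text{so that}\qquad(\lambda+1)\log\alpha\leq\Psi(B)\leq\lambda\log\alpha\leq0.
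\]
We have $\Psi(A_0)\geq(\lambda+1)\log(2\delta)\geq\lambda\log\delta$. Hence every $B$ with $\Psi(B)\geq\Psi(A_0)$ has $\nu(B)\geq\delta$. We claim that whenever Lemma~\ref{lem:step} applies to a line-free $B$ of this kind, it yields a subspace $V$ with $\Psi(B_V)\geq\Psi(B)+c_0/2$.

In the case of a density increment,
\[
\Psi(B_V)\geq(\lambda+1)\log(2\alpha)\geq\lambda\log\alpha+\lambda\log2-\ell\geq\Psi(B)+1.
\]
In the case of an entropy increment, write $\alpha_V=\nu(B_V)$. By convexity, $\E[\alpha_V\log\alpha_V]\geq\alpha\log\alpha-\ell\delta^3$. As $|\Psi(B)|=O(\ell^2)$,
\[
\E\left[\Ent(B_V)+\lambda\alpha_V\log\alpha_V-\alpha_V\Big(\Psi(B)+\frac{c_0}2\Big)\right]\geq\frac{c_0\alpha}2-O(\ell^2\delta^3)>0.
\]
Any $V$ for which the expression in brackets is positive has $\alpha_V>0$ and $\Psi(B_V)>\Psi(B)+c_0/2$. This proves the claim.

Starting from $A_0$, we can repeat this step as long as the dimension is at least $(\log n/\delta)^{C_6}$, and each step divides the dimension by at most this quantity. Since $\Psi$ stays in $[-4\ell^2,0]$, there are $O(\ell^2)$ steps. Therefore $n_0\leq(\log n/\delta)^{O(\ell^2)}$, which means that
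\[
\log n=O(\ell^3+\ell^2\log\log n).
\]
It follows that $\ell=\Omega((\log n)^{1/3})$. For large $n$ this forces $\delta<\delta_0$, and so $|A|=4\delta\cdot3^n\leq4\cdot3^n\exp(-c(\log n)^{1/3})$.
\end{proof}

\end{document}
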